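\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\cG}{\mathcal G}
\newcommand{\Div}[2]{\mathbf D(#1\|#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\val}{\mathsf{val}^*}
\newcommand{\eff}{\mathsf{eff}^*}
\newcommand{\win}{\mathsf{win}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ve}{\varepsilon}

\title{Small Value Parallel Repetition for Entangled Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a way for two players who cannot communicate to prepare an entangled state of which each knows only half the description. The probability of success depends only on a divergence that measures how badly each player estimates the other half. This is a quantum form of the sampling protocol of Braverman and Rao, and like that protocol it works even when the estimates are far from the truth.

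We use it to prove parallel repetition theorems for games whose entangled value $\delta$ tends to zero. For every projection game, $n$ copies have value at most $(9\delta^{1/4})^n$, which is optimal up to the constant in the exponent. For every two player game with answers of length $s$, they have value at most $\delta^{\Omega(n/s)}$. The earlier bounds for these classes were $2^{-\Omega(n)}$ and $2^{-\Omega(n/s)}$, however small $\delta$ was. We also prove a direct product theorem for quantum communication in terms of the quantum partition bound, under arbitrary input distributions. For general games our exponent falls short of the best classical one by a factor of $\log(1/\delta)$.
\end{abstract}

\section{Introduction}

Two players who cannot talk to each other would like to share a particular entangled state. The state arises from a publicly known one by applying an operator on each side. Each player knows one of the two operators, and has only an estimate of the other. They may start with any entanglement they like, and they may give up. With what probability can they succeed? The probability must be small when the estimates are poor, but one can hope that it does not depend on the dimension. We show that when the estimates are off by a divergence of $D$, the players can obtain a good approximation of the state with probability $e^{-O(D+1)}$.

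The model for this result is a classical protocol of Braverman and Rao \cite{BR11}. There, one player knows a distribution $P$, the other knows $Q$, and they agree on a sample from $P$ using about $\KL(P\|Q)$ bits. They scan a public tape of points with random heights. The first player takes the first point under the graph of $P$, and the second looks for it under an inflated graph of $Q$. Braverman \cite{Bra12} extended the method to distributions that neither player knows in full, and Kerenidis et al.\ \cite{KLL12} replaced the communication by a chance of aborting.

Several special cases have been solved in the quantum setting. The correlated sampling lemma of Dinur, Steurer and Vidick \cite{DSV15} applies when the players' descriptions nearly coincide. Anshu et al.\ \cite{AJM16} allow a large divergence, but the sender knows the whole state. Jain and Kundu \cite{JK21} allow the state to depend on both inputs, provided that the inputs are independent, which makes the estimates common knowledge. Our applications involve a large divergence, a state that depends on both inputs, and private estimates, all at once.

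\section{Consequences for Entangled Games}

In a game $\cG$, a referee draws questions $(X,Y)$ from a distribution $\mu$ and hands them to Players $A$ and $B$. They reply with $a\in\mathcal A$ and $b\in\mathcal B$, and win if $V(X,Y,a,b)=1$. We write $s=\log(|\mathcal A||\mathcal B|)$, and assume $s\ge\log 2$. In a \emph{projection game}, every $x,y,a$ admits at most one winning $b$. We shall relate three quantities.
\begin{itemize}
\item The \emph{entangled value} $\val(\cG)$ is the supremum of the winning probability of players who share a finite dimensional quantum state.
\item The value $\val(\cG^n)$ of the repeated game, in which the players get $n$ independent pairs of questions and must win on all of them.
\item The \emph{quantum partition bound} $\eff_\ve(\cG)$ \cite{LLR12,JK21}. Here the players may abort, and we say that they \emph{answer} if neither does. The bound is the infimum of $1/\Pr[\text{answer}]$ over entangled strategies that lose with probability at most $\ve$ conditioned on answering.
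\end{itemize}

For classical players, the theorem of Raz \cite{Raz98,Hol09} says that the value of $\cG^n$ decays exponentially. Its rate of decay stays bounded as the value $\delta$ of the original game tends to zero, and removing this defect took new ideas. Dinur and Steurer \cite{DS14} proved the bound $(4\delta)^{n/4}$ for projection games, which led to optimal NP-hardness for set cover. Braverman and Garg \cite{BG15} then proved the bound $\delta^{\Omega(n\log(1/\delta)/s)}$ for general games, using sampling at large divergence.

For entangled players, exponential decay was long known only for special classes, among them XOR games \cite{CSUU08}, unique games \cite{KRT10}, games with independent questions \cite{CS14,JPY14}, projection games \cite{DSV15} and anchored games \cite{BVY17}. The general case was settled this year \cite{OAI26a}: if $\val(\cG)=1-\ve$, then $\val(\cG^n)\le\exp(-\Omega(\ve^{O(1)}n/s))$. The power of $\ve$ has since been lowered to three \cite{Gap26}; see also \cite{Jai26} and the threshold theorem \cite{OAI26b}. When the value is small, these rates give $2^{-\Omega(n/s)}$ for general games and $2^{-\Omega(n)}$ for projection games. To our knowledge, it has remained open for both classes whether the rate grows as the value shrinks, as it does classically. We show that it does.

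\subsection{Our Results}

We write a bipartite vector as a matrix $\psi$, on which Player $A$ acts from the left and Player $B$ from the right. The norm $\|\cdot\|$ is the Frobenius norm. For positive semidefinite $F,G$ put
\[
\ip FG_\psi=\Tr(\psi^\dagger F\psi G)=\|\sqrt F\psi\sqrt G\|^2,
\]
dropping the subscript when $\psi$ is clear. The \emph{divergence} of two positive definite matrices is the positive semidefinite matrix
\[
\Div F{F'}=\int_0^\infty u\,(F'+u)^{-1}(F-F')(F+u)^{-1}(F-F')(F'+u)^{-1}\,du .
\]
For scalars it equals $f\log(f/f')-f+f'$.

Our main tool concerns the target $\sqrt F\psi\sqrt G$. Player $A$ knows $F$ and an estimate $G'$ of $G$. Player $B$ knows $G$ and an estimate $F'$ of $F$.

\begin{theorem}\label{thm:main}
Fix a $d\times d$ matrix $\psi$, a finite list of $d\times d$ positive definite matrices, and $\ell\ge4$. There are a matrix $\tau$ and contractions $M=M(F,G')$ and $N=N(F',G)$ such that for all $F,F',G,G'$ in the list:
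\begin{itemize}
\item $\|M\tau\|^2\le e^{4\ell}\ip F{G'}$ and $\|\tau N\|^2\le e^{4\ell}\ip{F'}G$;
\item writing $\Delta=\ip{\Div F{F'}}G+\ip F{\Div G{G'}}$,
\[
\|M\tau N-\sqrt F\psi\sqrt G\|^2\le\frac{4\Delta}\ell+2e^{-\ell}\big(\ip F{G'}+\ip{F'}G\big).
\]
\end{itemize}
\end{theorem}

The state $\tau$ plays the part of one point on the public tape, and $M,N$ are the players' tests. The second item says that a point accepted by both players is close to the target. The first says that neither player accepts many other points. This kind of sampling gives the entangled counterpart of the theorem of Dinur and Steurer, with the same power of the value.

\begin{theorem}[Projection games]\label{thm:proj}
For every projection game $\cG$ and every $n$,
\[
\val(\cG^n)\le\big(9\,\val(\cG)^{1/4}\big)^n .
\]
\end{theorem}

Playing the copies independently shows that $\val(\cG^n)\ge\val(\cG)^n$. So for projection games of small value, $\val(\cG^n)=\val(\cG)^{\Theta(n)}$. For general games we prove the following.

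\begin{theorem}[General games]\label{thm:gen}
There are absolute constants $\delta_0,c_0>0$ such that if $\val(\cG)\le\delta\le\delta_0$, then $\val(\cG^n)\le\delta^{c_0n/s}$ for every $n$.
\end{theorem}

The classical bound of \cite{BG15} has a further factor of $\log(1/\delta)$ in the exponent. We do not know whether that factor is present for entangled games (see Remark~\ref{rem:gap}).

Theorem~\ref{thm:gen} follows from a statement in which the players may also communicate.

\begin{theorem}[Direct product]\label{thm:dp}
Let $c=10^{-6}$ and $0<\ve<1$. Suppose that $\eff_\ve(\cG)\ge e^L$, where $c\ve^2L\ge1$. Then every entanglement assisted protocol that exchanges at most $c\ve^2Ln$ qubits, in any number of rounds, wins $\cG^n$ with probability at most
\[
(1-\ve/2)^{\,n\cdot\min\{1/2,\;c\ve^2L/s\}} .
\]
\end{theorem}

Jain and Kundu \cite{JK21} proved a theorem of this kind, for any number of players, when $\mu$ is a product distribution. Theorem~\ref{thm:dp} removes that restriction for two players.

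\subsection{Techniques}

The idea that we take from \cite{BR11} is to inflate each player's estimate until it covers the truth, and to pay for the inflation with the divergence. A simple case shows how this works with matrices. Suppose that the four operators are projections, and that the estimates already cover the truth: $F\preceq F'$ and $G\preceq G'$. Player $A$ knows $\alpha=F\psi G'$, Player $B$ knows $\beta=F'\psi G$, and the target $\phi=F\psi G$ has the two factorizations
\[
\phi=\alpha G=F\beta .
\]
Suppose also that all nonzero singular values of $\alpha$ and $\beta$ equal $\sigma$. Take $\tau=\sigma I$ and $M=\alpha/\sigma$, and let $N$ project onto the row space of $\beta$. Then $M\tau N=\alpha GN=F\beta N=\phi$, while $\|M\tau\|=\|\alpha\|$ and $\|\tau N\|=\|\beta\|$. The players obtain $\phi$ exactly, although neither of them knows it.

Two things must be added in general. First, the singular values vary, so the points on the tape need heights. The tests have to erase the height, since a record of it would destroy the superposition in the target. Grouping singular values by size is familiar from \cite{DSV15}, and weights like our heights appear in proofs of the operator space Grothendieck inequality \cite{RV14}.

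Second, a small divergence does not imply that $F$ is below a modest multiple of $F'$. Even when it is, the contraction taking $\sqrt{F'}$ to a multiple of $\sqrt F$ depends on both matrices, and no player knows both. We use the resolvent encoding $\Gamma(F')$ from \cite{OAI26a}, and construct a \emph{decoder} that depends only on $F$ and approximately recovers $\sqrt F$ from $\Gamma(F')$. It has squared norm at most $e^\ell$, and its squared error is at most $2/\ell$ times the divergence. This is the quantum form of inflating the estimate by $e^\ell$.

The encoding $\Gamma$ and its link to the matrix entropy $F\log F$ are due to \cite{OAI26a}, where they serve to show that certain states are very close. Lemmas~\ref{lem:entropy} and~\ref{lem:embed} are versions of that argument. The hybrid argument in Section~\ref{sec:proj} is from \cite{DS14,DSV15}. Our contribution is the decoder, together with the sampling of states that are far from what either player expects. We prove all of these steps in full.

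\section{Preliminaries}

\paragraph{Notation.} Logarithms are natural. Question and answer sets are finite, and each question has positive marginal probability. A \emph{contraction} has operator norm at most $1$. For a positive semidefinite matrix, \emph{band} $j\in\mathbb Z$ is the spectral projection onto $(2^{j-1},2^j]$, and band $-\infty$ is the projection onto the kernel.

\subsection{Information Theory}

We write $\KL$ for the usual divergence between distributions. It is convex, it does not increase under taking marginals, and $\KL(\nu\|\mu^m)\ge\sum_i\KL(\nu_i\|\mu)$, where the $\nu_i$ are the marginals of $\nu$. For matrices, the next identity takes the place of the chain rule.

\begin{lemma}\label{lem:entropy}
Let $F$ be a random positive definite matrix with finitely many values and mean $F'$. Then $\E\Div F{F'}=\E[F\log F]-F'\log F'$.
\end{lemma}
\begin{proof}
Put $U=F+u$ and $W=F'+u$. Then
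\[
W^{-1}(U-W)U^{-1}(U-W)W^{-1}=W^{-1}UW^{-1}-2W^{-1}+U^{-1},
\]
which has mean $\E U^{-1}-W^{-1}$. For $f>0$ we have $\int_0^T\frac u{f+u}du=T-f\log T+f\log f+o(1)$ as $T\to\infty$. Apply this to $F$ and to $F'$ and subtract. The terms $T-f\log T$ cancel in expectation.
\end{proof}

\subsection{Entangled Games}

A \emph{strategy} consists of a square matrix $\psi$ with $\|\psi\|=1$, and positive semidefinite matrices $A_x^a,B_y^b$ with $\sum_aA_x^a\preceq I$ and $\sum_bB_y^b\preceq I$. The players output $(a,b)$ with probability $\ip{A_x^a}{B_y^b}_\psi$, and the missing probability is that of aborting. An abort counts as a loss, so it does not raise the value. (Player $B$'s operators are written transposed, which is why they act from the right.)

A contraction is a test that a player can carry out, and that either accepts or rejects. If the players test $\psi$ with $M$ and $N$, then $A$ accepts with probability $\|M\psi\|^2$ and $B$ with probability $\|\psi N\|^2$. The unnormalized state when both accept is $M\psi N$.

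Given measurements $A_x^a,B_y^b$ and a family of matrices $\phi=(\phi_{xy})$, define
\[
\win(\phi)=\E\sum_{a,b}V(X,Y,a,b)\,\ip{A_X^a}{B_Y^b}_{\phi_{XY}} .
\]
This is a positive semidefinite quadratic form in $\phi$, and $\win(\phi)\le\E\|\phi_{XY}\|^2$.

\section{Proof of Theorem \ref{thm:main}}

We first build the decoder, and then the state $\tau$ and the two tests. At the end of the section we describe the protocol that uses them.

For positive definite $F$, define $\Gamma(F):\mathbb C^d\to L^2((0,\infty);\mathbb C^d)$ by
\[
(\Gamma(F)v)(u)=F(F+u)^{-1}v .
\]
Since $\int_0^\infty f^2(f+u)^{-2}du=f$, we have $\Gamma(F)^\dagger\Gamma(F)=F$. The decoder is the map in the opposite direction given by
\[
R(F)\xi=\int_0^\infty r_u(F)\xi(u)\,du,\qquad
r_u(f)=\begin{cases}\dfrac{f+u}{\ell u\sqrt f}&\text{if }e^{-\ell}f\le u\le f,\\[1ex]0&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{cl:decode}
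The operator $e^{-\ell/2}R(F)$ is a contraction. For every positive definite $F'$, the error $Z=\sqrt F-R(F)\Gamma(F')$ satisfies $Z^\dagger Z\preceq\frac2\ell\Div F{F'}$.
\end{claim}
\begin{proof}
For real functions $g_u$, the map $\xi\mapsto\int g_u(F)\xi(u)du$ has squared operator norm $\max_f\int g_u(f)^2du$, where $f$ ranges over the eigenvalues of $F$. The first assertion follows from
\[
\int r_u(f)^2du\le\frac{4f}{\ell^2}\int_{e^{-\ell}f}^\infty\frac{du}{u^2}=\frac{4e^\ell}{\ell^2}\le e^\ell .
\]
Next, $\int r_u(f)\frac f{f+u}du=\sqrt f$, so $R(F)\Gamma(F)=\sqrt F$. We also have
\[
F(F+u)^{-1}-F'(F'+u)^{-1}=u(F+u)^{-1}(F-F')(F'+u)^{-1}.
\]
Therefore $Z=\int g_u(F)K_u\,du$, where
\[
g_u(f)=r_u(f)\sqrt{\frac u{f+u}},\qquad K_u=\sqrt u\,(F+u)^{-1/2}(F-F')(F'+u)^{-1}.
\]
On its support $g_u(f)^2=\frac{f+u}{\ell^2uf}\le\frac2{\ell^2u}$, so $\int g_u(f)^2du\le2/\ell$. Hence every vector $v$ satisfies
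\[
\|Zv\|^2\le\frac2\ell\int\|K_uv\|^2du=\frac2\ell\,v^\dagger\Div F{F'}v.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal K$ be the span of the ranges of $\Gamma(H)$, over all $H$ in the list. It is finite dimensional. We view each $\Gamma$ as a map into $\mathcal K$ and restrict each $R$ to $\mathcal K$, which does not affect Claim~\ref{cl:decode}. Put $\phi=\sqrt F\psi\sqrt G$. Player $A$ knows the first two matrices below, and Player $B$ knows the last two:
\begin{align*}
P&=e^{-\ell/2}R(F),&\alpha&=e^{\ell/2}\sqrt F\,\psi\,\Gamma(G')^\dagger,\\
Q&=e^{-\ell/2}R(G)^\dagger,&\beta&=e^{\ell/2}\,\Gamma(F')\,\psi\sqrt G.
\end{align*}
Here $P,Q$ are contractions, $\|\alpha\|^2=e^\ell\ip F{G'}$ and $\|\beta\|^2=e^\ell\ip{F'}G$. Applying Claim~\ref{cl:decode} on each side gives
\begin{equation}\label{eq:two}
\|\phi-P\beta\|^2+\|\phi-\alpha Q\|^2\le2\Delta/\ell .
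\end{equation}

Let $E_j$ be the bands of $(\alpha\alpha^\dagger)^{1/2}$ and $E'_k$ the bands of $(\beta^\dagger\beta)^{1/2}$. Summing over the finite indices,
\begin{equation}\label{eq:rank}
\sum_j4^{j-1}\rank E_j\le\|\alpha\|^2,\qquad\sum_k4^{k-1}\rank E'_k\le\|\beta\|^2 .
\end{equation}
Let $t$ be the integer with $e^\ell\le2^t<2e^\ell$. Let $J$ be a finite set of integers containing every finite $j$ for which some input of Player $A$ has $E_j\ne0$. Define
\[
\tau=\sqrt{2t+1}\,\bigoplus_{j\in J}2^jI_{\mathcal K},\qquad
M_j=2^{-j}E_j\alpha,\qquad
N_j=\frac1{\sqrt{2t+1}}\,Q\sum_{k:\,|k-j|\le t}E'_k .
\]
Let $M$ be the block row with entries $M_j$, and $N$ the block column with entries $N_j$. Then $MM^\dagger=\sum_j4^{-j}E_j\alpha\alpha^\dagger\preceq I$. Also $N^\dagger N\preceq I$, because each $E'_k$ appears in at most $2t+1$ of the $N_j$. So both are contractions. By \eqref{eq:rank} and $e^\ell>22$,
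\begin{align*}
\|M\tau\|^2&=(2t+1)\|\alpha\|^2\le4^t\|\alpha\|^2\le e^{4\ell}\ip F{G'},\\
\|\tau N\|^2&\le\sum_k\rank E'_k\sum_{j\le k+t}4^j\le\tfrac{16}3\,4^t\|\beta\|^2\le e^{4\ell}\ip{F'}G .
\end{align*}
This proves the first item.

For the second, note that the maps $T\mapsto E_jTE'_k$ are mutually orthogonal projections on the space of matrices, and sum to the identity. Group them into three projections:
\begin{itemize}
\item $\Pi_0$ collects the pairs with $j,k$ finite and $|j-k|\le t$;
\item $\Pi_1$ collects those with $k$ finite and $j<k-t$, including $j=-\infty$;
\item $\Pi_2$ collects those with $j$ finite and $k<j-t$, including $k=-\infty$, and the pair $j=k=-\infty$.
\end{itemize}
By construction $M\tau N=\Pi_0(\alpha Q)$, and so
\[
\phi-M\tau N=\big[(\Pi_0+\Pi_1)(\phi-\alpha Q)+\Pi_2(\phi-P\beta)\big]+\big[\Pi_1(\alpha Q)+\Pi_2(P\beta)\big].
\]
The first bracket has squared norm at most $2\Delta/\ell$, by \eqref{eq:two}. The operator norm of $\sum_{j<k-t}E_j\alpha$ is at most $2^{k-t-1}$, so \eqref{eq:rank} gives
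\[
\|\Pi_1(\alpha Q)\|^2\le\sum_k4^{k-t-1}\rank E'_k\le4^{-t}\|\beta\|^2 .
\]
In the same way, using $\beta E'_{-\infty}=0$, we get $\|\Pi_2(P\beta)\|^2\le4^{-t}\|\alpha\|^2$. Thus the second bracket has squared norm at most $e^{-\ell}(\ip F{G'}+\ip{F'}G)$. The inequality $\|S+T\|^2\le2\|S\|^2+2\|T\|^2$ finishes the proof.
\end{proof}

The norm of $\tau$ may be enormous, so a single copy is rarely accepted. As in \cite{BR11}, this is cured by a long tape.

\begin{lemma}\label{lem:tape}
Let $M_x,N_y$ be contractions with $\|M_x\tau\|^2\le C$ and $\|\tau N_y\|^2\le C$ for all $x,y$. Put $\tilde\phi_{xy}=M_x\tau N_y$, and let $A_x^a,B_y^b$ be measurements on the output spaces. For every $0<\kappa\le1/4$ there is a strategy that, on questions $x,y$,
\begin{itemize}
\item outputs each $(a,b)$ with probability at least $(1-2\kappa)\frac\kappa C\ip{A_x^a}{B_y^b}_{\tilde\phi_{xy}}$;
\item answers with probability at most $\frac\kappa C\|\tilde\phi_{xy}\|^2+\kappa^2$.
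\end{itemize}
\end{lemma}
\begin{proof}
By adding to $\tau$ a diagonal entry on which both tests vanish, we may assume that $\|\tau\|^2=KC/\kappa$ for a positive integer $K$. The strategy is as follows.
\begin{enumerate}
\item The players share $K$ copies of $\tau/\|\tau\|$.
\item Player $A$ tests every copy with $M_x$, and Player $B$ tests every copy with $N_y$.
\item Each player measures the first copy that her own test accepted and outputs the result. If there is none, she aborts.
\end{enumerate}
The copies are independent, and a player accepts a given copy with probability at most $\kappa/K$. So with probability at least $1-2\kappa$, nobody accepts a copy before the $i$'th. The probability that both accept copy $i$ and that measuring it gives $(a,b)$ is $\frac\kappa{KC}\ip{A_x^a}{B_y^b}_{\tilde\phi_{xy}}$. Summing over $i$ gives the first item.

To answer, the players must either accept a common copy or accept two different copies. These events have probability at most $\frac\kappa C\|\tilde\phi_{xy}\|^2$ and $K^2(\kappa/K)^2$, respectively.
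\end{proof}

\section{Unnormalized Strategies}

Conditioning a strategy on some of its answers produces operators that no longer sum to the identity. In this section we attach a cost to such objects, show that a cheap one can be played, and show that a strategy for $\cG^n$ supplies a cheap one.

\begin{definition}
An \emph{unnormalized strategy} for $\cG$ consists of a square matrix $\psi$ and positive definite matrices $F_x^a,G_y^b$, with sums $F_x=\sum_aF_x^a$ and $G_y=\sum_bG_y^b$, such that $\nu(x,y)=\mu(x,y)\ip{F_x}{G_y}$ is a probability distribution. Its \emph{value} is
\[
\E\sum_{a,b}V(X,Y,a,b)\ip{F_X^a}{G_Y^b}.
\]
The players' estimates are $F'_y=\E[F_X|Y=y]$ and $G'_x=\E[G_Y|X=x]$. The \emph{divergence cost} is
\[
\KL(\nu\|\mu)+\E\ip{\Div{F_X}{F'_Y}}{G_Y}+\E\ip{F_X}{\Div{G_Y}{G'_X}} .
\]
All expectations here are under $\mu$.
\end{definition}

\begin{theorem}\label{thm:round}
Suppose that $\cG$ has an unnormalized strategy with value $v$ and divergence cost at most $D$. For every $0<\ve\le1$, there is a strategy that answers with probability at least $\exp(-2304(D+1)/\ve^2)$, and wins with probability at least $v-\ve$ conditioned on answering.
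\end{theorem}
\begin{proof}
Put $\eta=\ve/8$ and $\ell=4(D+1)/\eta^2$. Use the measurements
\begin{equation}\label{eq:meas}
A_x^a=F_x^{-1/2}F_x^aF_x^{-1/2},\qquad B_y^b=G_y^{-1/2}G_y^bG_y^{-1/2}.
\end{equation}
The family $\phi_{xy}=\sqrt{F_x}\psi\sqrt{G_y}$ then has $\E\|\phi_{XY}\|^2=1$ and $\win(\phi)=v$.

Observe that $\ip{F_x}{G'_x}=\nu(x)/\mu(x)$ and $\ip{F'_y}{G_y}=\nu(y)/\mu(y)$. Both ratios have mean $1$ under $\mu$. Call a question \emph{heavy} if its ratio exceeds $e^\ell$. The sum $\sum_x\nu(x)\log\frac{\nu(x)}{\mu(x)}$ is at most $\KL(\nu\|\mu)$, and its negative terms add up to at least $-1$. So the heavy $x$ have $\nu$-probability at most $(\KL(\nu\|\mu)+1)/\ell$, and likewise the heavy $y$.

Take $\tau$, $M_x=M(F_x,G'_x)$ and $N_y=N(F'_y,G_y)$ from Theorem~\ref{thm:main}, but replace the test by $0$ on each heavy question. Put $\tilde\phi_{xy}=M_x\tau N_y$. Pairs with a heavy question contribute exactly their $\nu$-probability to the squared error. Hence
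\[
\E\|\tilde\phi_{XY}-\phi_{XY}\|^2\le\frac{4(D-\KL(\nu\|\mu))}\ell+4e^{-\ell}+\frac{2(\KL(\nu\|\mu)+1)}\ell\le\eta^2 .
\]
It follows that $\win(\tilde\phi)$ is within $\eta(2+\eta)\le3\eta$ of $v$, and $\E\|\tilde\phi_{XY}\|^2$ is within $3\eta$ of $1$.

Apply Lemma~\ref{lem:tape} with $C=e^{4\ell}$ and $\kappa=\eta/C$. Write $\theta=\kappa/C$, so that $\kappa^2=\eta\theta$ and $2\kappa\le\eta$. The resulting strategy wins with probability at least $\theta(v-4\eta)$, and answers with probability between $\theta(1-4\eta)$ and $\theta(1+4\eta)$. Its conditional winning probability is therefore at least $v-8\eta=v-\ve$. Finally, $\theta(1-4\eta)\ge\frac\eta2e^{-8\ell}\ge e^{-9\ell}$, since $\eta/2\ge\ell^{-1/2}$.
\end{proof}

Now fix a strategy for $\cG^n$, with state $\psi$, questions $\mathbf X=(X_1,\dots,X_n)$ and $\mathbf Y=(Y_1,\dots,Y_n)$, and operators $A_{\mathbf x}^{\mathbf a},B_{\mathbf y}^{\mathbf b}$. For $S\subseteq[n]$, let $W_S$ be the event that the players answer and win every coordinate in $S$, and let $p_S=\Pr[W_S]$.

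\begin{lemma}\label{lem:embed}
Suppose that all the operators of the strategy are positive definite, that $|S|<n$, and that $p_S>0$. Then $\cG$ has an unnormalized strategy whose value is the average of $p_{S\cup\{i\}}/p_S$ over $i\notin S$, and whose divergence cost is at most
\[
\frac{3\log(1/p_S)+2|S|s}{n-|S|}.
\]
\end{lemma}
\begin{proof}
Renumber the coordinates so that $S=\{m+1,\dots,n\}$, and write $p=p_S$. Let $z$ range over the $e^{|S|s}$ ways for the two players to answer in $S$. Call $z$ \emph{good} if it wins all of $S$; this depends only on $X_S,Y_S$. Let $A^z(\mathbf x)$ be the sum of $A_{\mathbf x}^{\mathbf a}$ over the tuples $\mathbf a$ consistent with $z$. For $i\le m$, let $A_i^{z,a}(\mathbf x)$ be the part of this sum with $a_i=a$. Define $B^z$ and $B_i^{z,b}$ in the same way.

Put $T_i=(X_{<i},Y_{>i},X_S)$, which includes $Y_S$ and is independent of $(X_i,Y_i)$. Given $T_i,X_i,Y_i$, the tuples $\mathbf X$ and $\mathbf Y$ are independent. The law of the first does not depend on $Y_i$, and the law of the second does not depend on $X_i$.

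The unnormalized strategy is block diagonal. It has a block for each $i\le m$, each value $t$ of $T_i$, and each $z$ that is good for $t$. In this block the state is $\sqrt{\Pr[T_i=t]/(mp)}\cdot\psi$, and
\[
F_x^a=\E[A_i^{z,a}(\mathbf X)\mid T_i=t,X_i=x],\qquad G_y^b=\E[B_i^{z,b}(\mathbf Y)\mid T_i=t,Y_i=y].
\]
By the independence just noted, $\mu(x,y)\ip{F_x^a}{G_y^b}$ is the probability, given $W_S$, that a uniformly random coordinate $i\le m$ has questions $x,y$ and answers $a,b$. So $\nu$ is a distribution, and the value is as claimed. Given $W_S$, the first $m$ pairs of questions have density at most $1/p$ with respect to $\mu^m$. Hence $\KL(\nu\|\mu)\le\log(1/p)/m$.

We turn to the second term of the cost. From here on, brackets refer to the original state $\psi$. For each $z$, consider the martingale
\[
H_i^z=\E[A^z(\mathbf X)\mid X_S,\mathbf Y,X_{\le i}],\qquad i=0,\dots,m .
\]
In the block $(i,T_i,z)$, the matrix $F_{X_i}$ equals $H_i^z$ and the estimate $F'_{Y_i}$ equals $H_{i-1}^z$. Both are functions of $T_i,X_i,Y_i$, and $G_{Y_i}$ is the conditional expectation of $B^z(\mathbf Y)$ given these same variables. The second term is therefore $\Sigma/(mp)$, where
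\[
\Sigma=\E\sum_{z\text{ good}}\ \sum_{i=1}^m\ip{\Div{H_i^z}{H_{i-1}^z}}{B^z(\mathbf Y)} .
\]
Apply Lemma~\ref{lem:entropy} to the $i$'th summand, conditioned on $X_S,\mathbf Y,X_{<i}$. This conditioning fixes $B^z(\mathbf Y)$ and the goodness of $z$, so the sum over $i$ telescopes. Since $H_m^z\preceq I$,
\[
\Sigma=\E\sum_{z\text{ good}}\ip{H_m^z\log H_m^z-H_0^z\log H_0^z}{B^z(\mathbf Y)}
\le\E\sum_{z\text{ good}}\ip{-H_0^z\log H_0^z}{B^z(\mathbf Y)} .
\]
For all $h,\lambda>0$ we have $-h\log h\le(\log(1/\lambda)-1)h+\lambda$. Moreover, $\E\sum_{z\text{ good}}\ip{H_0^z}{B^z(\mathbf Y)}=p$ and $\ip I{B^z(\mathbf Y)}\le1$. Choosing $\lambda=pe^{-|S|s}$ gives
\[
\Sigma\le p\big(\log(1/p)+|S|s\big).
\]
So the second term is at most $(\log(1/p)+|S|s)/m$. The third term obeys the same bound, using the martingale that starts from $\mathbf X,Y_S$ and reveals $Y_m,Y_{m-1},\dots,Y_1$.
\end{proof}

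\section{Applications}

\subsection{A direct product theorem for quantum communication}

\begin{proof}[Proof of Theorem \ref{thm:dp}]
Write $h=c\ve^2L\ge1$ and $k=\lceil n\min\{1/2,h/s\}\rceil$. Suppose that a protocol with $q\le hn$ qubits wins with probability greater than $(1-\ve/2)^k$.

We remove the communication as in \cite{LLR12}. By teleportation, we may assume that the protocol sends exactly $2q$ classical bits. The players publicly guess these bits. Each runs her own side as if the other's bits were as guessed, and aborts if one of her own bits differs from the guess. Every pair of outputs now appears with exactly $4^{-q}$ times its original probability. We obtain a strategy with
\[
p_\emptyset>e^{-2hn}\qquad\text{and}\qquad p_{[n]}>(1-\ve/2)^kp_\emptyset .
\]
These inequalities are strict, so they survive if each player gives a uniformly random answer with a sufficiently small positive probability. We may thus assume that all operators are positive definite.

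Let $S$ be any set with $|S|\le k-1$. Then $|S|<n/2$ and $|S|s\le hn$. Also $k\log2\le(k-1)s+1\le2hn$, and therefore
\[
\log(1/p_S)\le\log(1/p_{[n]})\le2hn+k\log2\le4hn .
\]
Lemma~\ref{lem:embed} gives an unnormalized strategy of divergence cost at most $28h$. If its value were at least $1-\ve/2$, then Theorem~\ref{thm:round}, with accuracy $\ve/2$, would give a strategy that has conditional losing probability at most $\ve$ and answers with probability at least
\[
\exp(-9216\cdot29h/\ve^2)=\exp(-267264\,cL)>e^{-L}.
\]
This contradicts $\eff_\ve(\cG)\ge e^L$. So some $i\notin S$ has $p_{S\cup\{i\}}\le(1-\ve/2)p_S$.

Starting from the empty set and adding $k$ such coordinates in turn, we get $p_{[n]}\le(1-\ve/2)^kp_\emptyset$, a contradiction.
\end{proof}

\subsection{General games of small value}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Take $\delta_0=e^{-4/c}/2$ and $c_0=c/32$, with $c$ as in Theorem~\ref{thm:dp}. We may assume $\delta>0$.

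Suppose first that $\log(1/\delta)\le2s$. A strategy that wins with conditional probability at least $1/2$ answers with probability at most $2\delta$. So $\eff_{1/2}(\cG)\ge e^L$ for $L=\log(1/(2\delta))$. Here $cL/4\ge1$, $L\ge\frac12\log(1/\delta)$ and $cL/(4s)\le1/2$. Theorem~\ref{thm:dp}, for protocols that send nothing, gives
\[
\val(\cG^n)\le(3/4)^{cLn/(4s)}\le\delta^{c_0n/s}.
\]

Now suppose that $\log(1/\delta)>2s$. Let $\rho$ be the probability that the questions admit any winning answers. Random answers win with probability at least $\rho e^{-s}$, so $\rho\le\delta e^s\le\sqrt\delta$. Hence $\val(\cG^n)\le\rho^n\le\delta^{n/2}\le\delta^{c_0n/s}$.
\end{proof}

\begin{remark}\label{rem:gap}
To match \cite{BG15} by this route, one would have to play an unnormalized strategy whose value is only $\delta^{\Omega(1)}$. The additive error in Theorem~\ref{thm:round} is too large for that. For projection games we can make the error polynomially small at polynomial cost, as we show next.
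\end{remark}

\subsection{Projection games}\label{sec:proj}

In the following lemma a bound on the norms takes the place of the divergence cost. The decoder is then unnecessary, and the tape with heights suffices.

\begin{lemma}\label{lem:l2}
Let $F_x^a,G_y^b$ be positive semidefinite matrices whose sums $F_x=\sum_aF_x^a$ and $G_y=\sum_bG_y^b$ satisfy $\|F_x\|,\|G_y\|\le1$ for all $x,y$. If
\[
\E\sum_{a,b}V(X,Y,a,b)\Tr(F_X^aG_Y^b)\ge\gamma
\]
for some $0<\gamma\le1$, then $\val(\cG)\ge\gamma^2/6144$.
\end{lemma}
\begin{proof}
Use the measurements \eqref{eq:meas}, with inverses taken on the support. Then the family $\phi_{xy}=\sqrt{F_x}\sqrt{G_y}$ has $\win(\phi)\ge\gamma$. Let $t$ be the integer with $8/\gamma\le2^t<16/\gamma$. Let $E_j$ and $E'_k$ be the bands of $F_x$ and $G_y$, and put
\[
\tilde\phi_{xy}=\sum_{j,k\in\mathbb Z:\ |j-k|\le t}E_j\phi_{xy}E'_k .
\]
In the eigenbases of $F_x$ and $G_y$, the entries of $\phi_{xy}$ are $\sqrt{f_ig_{i'}}\,U_{ii'}$, where $U$ is unitary and $f_i,g_{i'}$ are the eigenvalues. In a nonzero entry that was discarded, one eigenvalue is more than $2^t$ times the other, so $f_ig_{i'}\le2^{-t}(f_i^2+g_{i'}^2)$. Hence
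\[
\|\phi_{xy}-\tilde\phi_{xy}\|^2\le2^{-t}(\|F_x\|^2+\|G_y\|^2)\le\gamma/4 .
\]
Since $\sqrt\win$ is a seminorm, $\win(\tilde\phi)\ge(\sqrt\gamma-\sqrt\gamma/2)^2=\gamma/4$.

Let $j$ range over the finitely many integers that index a nonzero band of some $F_x$ or $G_y$, and put $h_j=3\cdot2^j$. Let $\tau$ be block diagonal, with two blocks $h_jI$ for each $j$. The corresponding entries of the row $M_x$ and the column $N_y$ are
\begin{align*}
M_{j,1}&=\sqrt{F_x/h_j}\;E_j,&N_{j,1}&=\sqrt{G_y/h_j}\;(E'_{j-t}+\dots+E'_j),\\
M_{j,2}&=\sqrt{F_x/h_j}\;(E_{j-t}+\dots+E_{j-1}),&N_{j,2}&=\sqrt{G_y/h_j}\;E'_j .
\end{align*}
Then $M_x\tau N_y=\tilde\phi_{xy}$. On either side, an eigenvalue $f$ in band $k$ occurs at most twice with $j=k$, and at most once with each of $j=k+1,\dots,k+t$. Summing over its occurrences,
\[
\sum f/h_j\le f2^{-k}\le1,\qquad\sum fh_j\le3f\cdot2^{k+t+1}\le12\cdot2^tf^2 .
\]
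The first bound shows that $M_x$ and $N_y$ are contractions. The second shows that $\|M_x\tau\|^2$ and $\|\tau N_y\|^2$ are at most $C=192/\gamma$. Lemma~\ref{lem:tape} with $\kappa=1/4$ gives a strategy that wins with probability at least $\win(\tilde\phi)/(8C)\ge\gamma^2/6144$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Fix a strategy that wins $\cG^n$ with probability $p>0$, and put $\gamma=p^{2/n}$. After local changes of basis, its state $\psi$ is positive semidefinite. For an operator $A$ of either player, write $\hat A=\psi^{1/2}A\psi^{1/2}$, so that $\ip AB_\psi=\Tr(\hat A\hat B)$.

For $0\le i\le n$, define
\[
H(y_{\le i},b_{\le i},x_{>i})=\E\sum_{\mathbf a}\Big(\prod_{j\le i}V(X_j,y_j,a_j,b_j)\Big)\hat A^{\mathbf a}_{X_{\le i},x_{>i}},
\]
where the $X_j$ are drawn independently from $\mu(\cdot|y_j)$. Put
\[
\Phi_i=\max_{x_{>i}}\ \E_{Y_{\le i}}\sum_{b_{\le i}}\|H(Y_{\le i},b_{\le i},x_{>i})\|^2 .
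\]
Since $0\preceq\sum_{\mathbf a}\hat A_{\mathbf x}^{\mathbf a}\preceq\psi$, we have $\Phi_0\le1$. Positive semidefinite matrices have nonnegative inner products, so $\sum_{\mathbf b}\|\hat B_{\mathbf y}^{\mathbf b}\|^2\le\|\sum_{\mathbf b}\hat B_{\mathbf y}^{\mathbf b}\|^2\le1$. By Cauchy--Schwarz,
\[
p=\E\sum_{\mathbf b}\Tr\big(H(\mathbf Y,\mathbf b)\hat B_{\mathbf Y}^{\mathbf b}\big)\le\sqrt{\Phi_n}.
\]
Thus $\Phi_n\ge\gamma^n$. Let $i\ge1$ be the first index with $\Phi_i\ge\gamma^i$, so that $\Phi_{i-1}\le\gamma^{i-1}$. Fix $x_{>i}$ attaining the maximum in $\Phi_i$.

Let $F_x^a$ be block diagonal, with a block for each $(y_{<i},b_{<i})$ equal to
\[
\sqrt{\frac{\Pr[Y_{<i}=y_{<i}]}{\gamma^{i-1}}}\ \E\sum_{\mathbf a:\,a_i=a}\Big(\prod_{j<i}V(X_j,y_j,a_j,b_j)\Big)\hat A^{\mathbf a}_{X_{<i},x,x_{>i}},
\]
where again $X_j$ is drawn from $\mu(\cdot|y_j)$. Then $\|F_x\|^2\le\Phi_{i-1}/\gamma^{i-1}\le1$ for every $x$. Define
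\[
G_y^b=\E\Big[\sum_aV(X,y,a,b)F_X^a\ \Big|\ Y=y\Big].
\]
In a projection game $\sum_bV(x,y,a,b)\le1$. So $0\preceq G_y\preceq\E[F_X|Y=y]$, and hence $\|G_y\|\le1$. Finally,
\[
\E\sum_{a,b}V(X,Y,a,b)\Tr(F_X^aG_Y^b)=\E\sum_b\|G_Y^b\|^2=\frac{\Phi_i}{\gamma^{i-1}}\ge\gamma .
\]
Lemma~\ref{lem:l2} gives $p^{4/n}=\gamma^2\le6144\,\val(\cG)\le9^4\,\val(\cG)$, which is the theorem.
\end{proof}

\begin{thebibliography}{CSUU08}\small

\bibitem[AJM+16]{AJM16} A. Anshu, R. Jain, P. Mukhopadhyay, A. Shayeghi and P. Yao. New one shot quantum protocols with application to communication complexity. \emph{IEEE Trans. Inform. Theory}, 2016.

\bibitem[BG15]{BG15} M. Braverman and A. Garg. Small value parallel repetition for general games. \emph{STOC}, 2015.

\bibitem[BR11]{BR11} M. Braverman and A. Rao. Information equals amortized communication. \emph{FOCS}, 2011. arXiv:1106.3595.

\bibitem[Bra12]{Bra12} M. Braverman. Interactive information complexity. \emph{STOC}, 2012.

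\bibitem[BVY17]{BVY17} M. Bavarian, T. Vidick and H. Yuen. Hardness amplification for entangled games via anchoring. \emph{STOC}, 2017.

\bibitem[CS14]{CS14} A. Chailloux and G. Scarpa. Parallel repetition of entangled games with exponential decay via the superposed information cost. \emph{ICALP}, 2014.

\bibitem[CSUU08]{CSUU08} R. Cleve, W. Slofstra, F. Unger and S. Upadhyay. Perfect parallel repetition theorem for quantum XOR proof systems. \emph{Computational Complexity}, 2008.

\bibitem[DS14]{DS14} I. Dinur and D. Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.

\bibitem[DSV15]{DSV15} I. Dinur, D. Steurer and T. Vidick. A parallel repetition theorem for entangled projection games. \emph{Computational Complexity}, 2015.

\bibitem[Gap26]{Gap26} \emph{Parallel repetition for entangled games with gap exponent three}. Preprint, 2026, as cited in \cite{Jai26}.

\bibitem[Hol09]{Hol09} T. Holenstein. Parallel repetition: simplification and the no-signaling case. \emph{Theory of Computing}, 2009.

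\bibitem[Jai26]{Jai26} R. Jain. Parallel repetition for entangled games via conditional relative entropy. arXiv:2610.21410, 2026.

\bibitem[JK21]{JK21} R. Jain and S. Kundu. A direct product theorem for quantum communication complexity with applications to device-independent QKD. \emph{FOCS}, 2021.

\bibitem[JPY14]{JPY14} R. Jain, A. Pereszl\'enyi and P. Yao. A parallel repetition theorem for entangled two-player one-round games under product distributions. \emph{CCC}, 2014.

\bibitem[KLL+12]{KLL12} I. Kerenidis, S. Laplante, V. Lerays, J. Roland and D. Xiao. Lower bounds on information complexity via zero-communication protocols and applications. \emph{FOCS}, 2012.

\bibitem[KRT10]{KRT10} J. Kempe, O. Regev and B. Toner. Unique games with entangled provers are easy. \emph{SIAM J. Comput.}, 2010.

\bibitem[LLR12]{LLR12} S. Laplante, V. Lerays and J. Roland. Classical and quantum partition bound and detector inefficiency. \emph{ICALP}, 2012.

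\bibitem[OAI26a]{OAI26a} OpenAI. Quantum parallel repetition. Chapter 6 of \emph{Ten Advances in Mathematics and Theoretical Computer Science}, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. Threshold parallel repetition for finite-dimensional entangled games. Preprint, September 2026.

\bibitem[Raz98]{Raz98} R. Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 1998.

\bibitem[RV14]{RV14} O. Regev and T. Vidick. Elementary proofs of Grothendieck theorems for completely bounded norms. \emph{J. Operator Theory}, 2014.

\end{thebibliography}
\end{document}
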